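\documentclass[10pt]{amsart}
\usepackage{amsthm,amsmath,amssymb,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\op}{\operatorname}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\hp}{\mathfrak{h}^{\perp}}
\newcommand{\z}{\mathfrak{z}^*}
\newcommand{\zr}{\mathfrak{z}^*_{\mathrm{reg}}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Gh}{\widehat{G}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Ind}{\operatorname{Ind}}
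\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Asymptotic distribution of Plancherel measures]{On the asymptotic distribution of Plancherel measures for homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{22E46, 43A85}
\keywords{Plancherel measure, homogeneous space, orbit method, Weyl law, Tauberian theorem, discrete series}

\begin{abstract}
Let $G$ be a real linear reductive group and let $H$ be a closed subgroup. For $H$ unimodular and locally algebraic, Harris and Oshima showed that the support of $L^2(G/H)$ and the image of the moment map have the same generic directions at infinity. We prove an asymptotic formula for the Plancherel measure itself, with no hypothesis on $H$.

The spectral measure of a bump function of width $1/T$ on $G/H$ is compared with the Euclidean spectral measure of the same function on the tangent space. The comparison holds for every Borel subset of the unitary dual, singular and nontempered representations included, and its error comes from a boundary layer of unit width. In the directions treated by Harris and Oshima this is a Weyl law with optimal remainder, which remains an asymptotic formula on windows whose radius tends to infinity arbitrarily slowly. We also compute the share of each series of representations, and show that discrete series carry a positive share when elliptic elements have an interior point in the moment map image.
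\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $G_\C$ be a connected complex reductive group defined over $\R$, and let $G$ be an open subgroup of its group of real points. Let $H\subset G$ be any closed subgroup such that $X=G/H$ has dimension $n\geq1$. Write $\g$ and $\mathfrak h$ for the Lie algebras and $\hp\subset\g^*$ for the annihilator of $\mathfrak h$. The square integrable half-densities on $X$ form a unitary representation of $G$, which decomposes over the unitary dual:
\[
L^2(X)\simeq\int_{\Gh}^{\oplus}\pi^{\oplus n(\pi)}\,dm(\pi).
\]
The Plancherel measure $m$ is defined only up to equivalence, so a quantitative statement about it must involve a test vector. A vector $v$ has the \emph{spectral measure}
\[
m_v(E)=\|p_Ev\|^2=\int_E\|v(\pi)\|^2\,dm(\pi),
\]
where $p_E$ is the central projection attached to a Borel set $E\subset\Gh$. We will determine the asymptotic behavior of $m_v$ when $v$ concentrates at a point of $X$.

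We recall some earlier work.
\begin{itemize}
\item Plancherel formulas are known for groups and symmetric spaces. See \cite{DKKS} for real spherical spaces and \cite{AHNS} for a recent description of the support for a class of symmetric spaces. For general subgroups there are criteria for temperedness \cite{BK15,Li26}.
\item Asymptotic statements about the support were obtained from wave front sets by Harris, He and \'Olafsson \cite{HHO16}, Harris and Weich \cite{HW17}, and Harris and Oshima \cite{HO24}.
\item Asymptotic formulas for spectral measures are classical under compactness assumptions. We mention Heckman's theorem for compact groups \cite{He82}, the Weyl laws of H\"ormander \cite{Ho68} and Colin de Verdi\`ere \cite{CdV79}, and that of Duistermaat, Kolk and Varadarajan \cite{DKV79} for the spherical spectrum of a uniform lattice. Nelson and Venkatesh \cite{NV21} use microlocal methods to compare Harish-Chandra's Plancherel measure with Lebesgue measure on $\g^*$ and to evaluate relative characters for Gan--Gross--Prasad pairs.
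\end{itemize}

The orbit method predicts that the representations in $\supp L^2(X)$ correspond to the coadjoint orbits in $G\cdot\hp$, the image of the moment map $T^*X\to\g^*$. (We omit the customary factor $\sqrt{-1}$.) The closest result to ours is the following form of this prediction.

Following \cite{HO24}, call $X$ \emph{unimodular and locally algebraic} if it has an invariant density and $\mathfrak h$ is the Lie algebra of a real algebraic subgroup. By a theorem of Knop \cite{Kno94}, there are then a Levi subalgebra $\mathfrak l_X\subset\g_\C$ and a subspace $\mathfrak a_X^*\subset Z(\mathfrak l_X)^*$ with centralizer $\mathfrak l_X$ such that $G_\C\cdot\hp_\C$ and $G_\C\cdot\mathfrak a_X^*$ have the same closure. Let $\mathfrak l\subset\g$ be a Levi subalgebra whose complexification is conjugate to $\mathfrak l_X$. Put $\z=Z(\mathfrak l)^*$, and let $\zr$ be the set of its elements with centralizer $\mathfrak l$. An orbit $\cO=G\cdot\lambda$ with $\lambda\in\zr$ in the good range, together with a suitable character $\Gamma$ of a double cover of the stabilizer, defines $\pi(\cO,\Gamma)\in\Gh$ by cohomological and parabolic induction \cite[\S2]{HO24}. Write $\Gh^{\mathfrak l}$ for the set of these representations and $\op{AC}$ for the asymptotic cone.

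\begin{fact}[{\cite[Theorem 1.3]{HO24}}]\label{fact:HO}
If $X$ is unimodular and locally algebraic, then
\[
\op{AC}\bigl(\{\lambda\in\zr\mid\pi(G\cdot\lambda,\Gamma)\in\supp L^2(X)\text{ for some }\Gamma\}\bigr)\cap\zr
=\overline{G\cdot\hp}\cap\zr .
\]
\end{fact}

This locates the support at distance $T$ from the origin with precision $o(T)$, away from singular directions. It gives no information on mass. To state our results we need a parameter for every $\pi\in\Gh$.

Realize $G$ as a subgroup of $\op{GL}(k,\R)$ stable under transposition. Let $\theta$, $K$ and $\g=\mathfrak k+\mathfrak p$ be the resulting Cartan involution, maximal compact subgroup and Cartan decomposition. Identify $\g^*$ with $\g$ by the trace form, and let $|\cdot|$ be the Hilbert--Schmidt norm. An element is \emph{normal} if it commutes with its transpose. By the Langlands classification, $\pi$ is infinitesimally a Langlands submodule of
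\begin{equation}\label{eq:standard}
\Ind_{MAN_P}^G(\sigma\otimes e^{\beta+i\lambda_n}),\qquad\beta,\lambda_n\in\mathfrak a^*,
\end{equation}
where $MA$ is $\theta$-stable and $\sigma$ is a discrete series of $M$ with Harish-Chandra parameter $i\lambda_c$. The normal element
\[
\lambda_\pi:=\lambda_c+\lambda_n\in\g^*
\]
is determined by $\pi$ up to $K$-conjugacy. For $\pi=\pi(\cO,\Gamma)$ it lies within a bounded distance of a normal point of $\cO$, by the computation of Langlands parameters in \cite[\S2]{HO24}.

\begin{definition}
For $\xi,\lambda\in\g^*$ and $E\subset\Gh$ put
\[
\delta(\xi,\lambda)=\inf_{\cO}\bigl(\op{dist}(\xi,\cO)+\op{dist}(\lambda,\cO)\bigr),\qquad
\delta(\xi,E)=\inf_{\pi\in E}\delta(\xi,\lambda_\pi),
\]
where $\cO$ runs over all coadjoint orbits.
\end{definition}

Fix a chart of $X$ centered at the base point, with values in $\g/\mathfrak h$ and with the identity as its differential there. Fix $\varphi\in C_c^\infty(\g/\mathfrak h)$ with $\|\varphi\|_2=1$. For large $T$, let $m_T$ be the spectral measure of the unit vector
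\[
v_T=T^{n/2}\varphi(Tx)\,|dx|^{1/2}\in L^2(X).
\]
Its Euclidean counterpart is the probability measure
\[
d\nu(\xi)=(2\pi)^{-n}|\widehat\varphi(\xi)|^2d\xi\quad\text{on }\hp,\qquad
\widehat\varphi(\xi)=\int\varphi(x)e^{i\xi(x)}dx .
\]
We write $d_N\xi=(1+|\xi|)^{-N}d\xi$ on $\hp$ and $E^c=\Gh\setminus E$. Our main result is the following.

\begin{theorem}\label{thm:main}
For every $N>n$ there is a constant $C_N$ such that, for all large $T$ and all Borel sets $E\subset\Gh$ and $S\subset\hp$,
\[
|m_T(E)-\nu(S)|\leq C_N\int_S\frac{d_N\xi}{(1+\delta(T\xi,E^c))^N}
+C_N\int_{\hp\setminus S}\frac{d_N\xi}{(1+\delta(T\xi,E))^N}.
\]
\end{theorem}

Take for $S$ the set of $\xi$ such that $T\xi$ is closer to $E$ than to $E^c$. The error is then concentrated where $T\xi$ is within a bounded distance of both sets. The set $E$ needs no regularity, may depend on $T$, and may separate representations with the same infinitesimal character.

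We next express this in terms of parameters. Let $\cC$ be the set of $K$-orbits of normal elements, with the quotient metric $d$. It is also the set of closed coadjoint orbits. Let $\kappa\colon\g^*\to\cC$ send $\xi$ to the orbit of its semisimple part. Let $\overline m_T$ be the image of $m_T$ under $\pi\mapsto\kappa(\lambda_\pi/T)$, and put $\overline\nu=\kappa_*\nu$.

\begin{theorem}\label{thm:limit}
The measures $\overline m_T$ converge weakly to $\overline\nu$. More precisely, for a bounded function $f$ on $\cC$, the difference $\int f\,d\overline m_T-\int f\,d\overline\nu$ is
\begin{enumerate}[{\rm (i)}]
\item $O(T^{-1/k})$, uniformly in $f$, if $f$ is $1$-Lipschitz;
\item $O(T^{-1})$ if $f\circ\kappa$ is locally Lipschitz on $\g^*$ with a gradient of polynomial growth;
\item $O(T^{-1})$, uniformly in $f$, if $f$ is $1$-Lipschitz and $H$ is discrete.
\end{enumerate}
\end{theorem}

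Let $e$ be the largest dimension of an orbit meeting $\hp$, and let $\cC_X\subset\cC$ be the open set of closed orbits of dimension at least $e$. Let $r$ be the generic rank of the map sending $\xi\in\hp$ to its characteristic polynomial. In the setting of Fact~\ref{fact:HO} we have $r=\dim_\C\mathfrak a_X^*$ and $\overline\nu(\cC_X)=1$, and $\cC_X$ contains every $\kappa(\zr)$. The next theorem thus covers all the directions in Fact~\ref{fact:HO}. For $\Omega\subset\cC$ put $d_\Omega(y)=d(y,\Omega)+d(y,\cC\setminus\Omega)$.

\begin{theorem}\label{thm:weyl}\
\begin{enumerate}[{\rm (i)}]
\item Let $Q\subset\cC_X$ be compact and let $N>n$. Uniformly in Borel sets $\Omega\subset Q$,
\[
\overline m_T(\Omega)=\overline\nu(\Omega)+O\Bigl(\int_{\hp}\bigl(1+T\,d_\Omega(\kappa(\xi))\bigr)^{-N}d_N\xi\Bigr).
\]
\item For $\overline\nu$-almost every $y\in\cC_X$ there is $\epsilon>0$ such that, for $1\leq R\leq\epsilon T$,
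\[
m_T\bigl(\{\pi\mid d(\kappa(\lambda_\pi),Ty)\leq R\}\bigr)=\overline\nu\bigl(B(y,R/T)\bigr)\bigl(1+O(1/R)\bigr),
\]
and $\overline\nu(B(y,R/T))\asymp(R/T)^r$.
\end{enumerate}
\end{theorem}

The errors $O(T^{-1})$ and $O(1/R)$ above cannot be improved; see \S\ref{sec:examples}. In \S\ref{sec:proof} we recover Fact~\ref{fact:HO} and prove the following corollary. Both deductions use the algebraic part of \cite{HO24}. The second assertion is a quantitative form of the existence theorem for discrete series \cite[Theorem 1.7]{HO24}.

\begin{corollary}\label{cor:series}
Let $X$ be unimodular and locally algebraic, and let $\mathfrak l$ be as in Fact~\ref{fact:HO}. Let $\op{Disc}(X)$ be the set of irreducible subrepresentations of $L^2(X)$. Then
\begin{align*}
\lim_{T\to\infty}m_T(\Gh^{\mathfrak l})&=\nu(\hp\cap G\cdot\zr),\\
\liminf_{T\to\infty}m_T(\op{Disc}(X))&\geq\nu(\{\xi\in\hp\mid\xi\text{ is elliptic}\}).
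\end{align*}
\end{corollary}

Theorem~\ref{thm:main} is a special case of a Tauberian theorem. It says that the germ at the identity of a positive definite function determines its spectral measure down to unit scale.

\begin{theorem}\label{thm:tauber}
Let $v$ be a smooth vector in a unitary representation $\Pi$ of $G$. Suppose that
\begin{equation}\label{eq:germ}
\langle\Pi(\exp Y)v,v\rangle=\int_{\g^*}e^{i\xi(Y)}b(Y,\xi)\,dw(\xi)\qquad(|Y|<\epsilon_0),
\end{equation}
where $w$ is a finite positive measure and $b$ is measurable, smooth in $Y$, and satisfies $|\partial_Y^\alpha b|\leq B_\alpha$ for all $\alpha$. Then for every $N$ and all Borel sets $E\subset\Gh$ and $S\subset\g^*$,
\[
\Bigl|m_v(E)-\int_Sb(0,\xi)\,dw\Bigr|\leq C\int_S\frac{dw}{(1+\delta(\xi,E^c))^N}+C\int_{\g^*\setminus S}\frac{dw}{(1+\delta(\xi,E))^N}.
\]
The constant $C$ depends only on $G$, $N$, $\epsilon_0$ and the $B_\alpha$.
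\end{theorem}

The proof has three steps. In \S\ref{sec:norms} we attach a norm to each $\eta\in\g^*$ and divide $\g^*$ into the unit balls of these norms. In \S\ref{sec:localized} we show that if $\pi$ contains a vector localized in the ball at $\eta$, then $\delta(\eta,\lambda_\pi)$ is bounded. In \S\ref{sec:tauber} we quantize a partition of unity subordinate to the balls. Each piece commutes with $p_E$, and only the pieces near the boundary of $E$ contribute to the error. No character formula is used.

Localized vectors and the quantization of functions on $\g^*$ were developed by Nelson and Venkatesh \cite{NV21}. At points of size $T$ in regular directions, our balls have the shape of Nelson's regions \cite{Ne23}: size $T^{1/2}$ along the orbit and size $1$ across it. Our norms extend this shape uniformly to all of $\g^*$, as a slowly varying metric in the sense of \cite[\S18.4]{Ho85}. Their use is modeled on Howe's Kirillov theory for compact $p$-adic groups \cite{How77}. Proposition~\ref{prop:gap} is an archimedean analogue of the intertwining of minimal $K$-types in \cite{MP94}.

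One point remains open. Near singular elements $\kappa$ is only H\"older continuous, so a layer of unit width for $\delta$ can be wide for $d$. This causes the loss in Theorem~\ref{thm:limit}~(i).

\begin{question}
Does Theorem~\ref{thm:limit}~(iii) hold for every closed subgroup $H$?
\end{question}

Below, $a\lesssim b$ means $a\leq Cb$. The constant may depend on the group, on orders of differentiation and decay, and on other fixed data. It never depends on $T$, on points of $\g^*$, on representations, or on the sets $E$ and $S$.

\section{Norms attached to the Kirillov--Kostant--Souriau form}\label{sec:norms}

In this section $\g$ can be any Lie algebra with an inner product. We write $g\cdot\eta$ and $Y\cdot\eta$ for the coadjoint actions. For $\eta\in\g^*$, define a skew operator $B_\eta$, a positive operator $A_\eta$ and a Euclidean norm on $\g$ by
\[
(B_\eta Y,Z)=\eta([Y,Z]),\qquad A_\eta=(1-B_\eta^2)^{1/2},\qquad|Y|_\eta^2=(A_\eta Y,Y).
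\]
The dual norm on $\g^*$ is also denoted by $|\cdot|_\eta$. We have
\begin{equation}\label{eq:basic}
|Y|\leq|Y|_\eta,\qquad|\eta([Y,Z])|\leq|Y|_\eta|Z|_\eta,\qquad|A_\eta Y|^2=|Y|^2+|Y\cdot\eta|^2.
\end{equation}
For $t\geq1$ put $|Y|_{\eta,t}^2=t^2|Y|^2+|Y|_\eta^2$.

\begin{lemma}\label{lem:bracket}
There is $C_1\geq1$ such that, for all $\eta$, all $t\geq1$ and all $Y,Z\in\g_\C$,
\[
|[Y,Z]|_{\eta,t}\leq C_1t^{-1}|Y|_{\eta,t}|Z|_{\eta,t}.
\]
In particular the bracket is uniformly bounded for $|\cdot|_\eta$.
\end{lemma}

\begin{proof}
Let $e_a$ be an orthonormal eigenbasis for $A_\eta$, with eigenvalues $s_a$. The identity $[Y,Z]\cdot\eta=Y\cdot(Z\cdot\eta)-Z\cdot(Y\cdot\eta)$ and \eqref{eq:basic} give $|A_\eta[e_a,e_b]|\lesssim s_a+s_b$. Since $|Y|_\eta^2\leq|Y||A_\eta Y|$, we get $|[e_a,e_b]|_\eta\lesssim s_a^{1/2}+s_b^{1/2}$. Hence $|[Y,Z]|_\eta\lesssim|Y|_\eta|Z|+|Y||Z|_\eta$. Now use $|Y|\leq t^{-1}|Y|_{\eta,t}$.
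\end{proof}

The next lemma shows that the unit ball at $\eta$ stays within a bounded distance of the orbit of $\eta$.

\begin{lemma}\label{lem:cell}
Let $\xi,\eta\in\g^*$ and $L=1+|\xi-\eta|_\eta$. There is $Z\in\g$ with $|Z|\leq1$ and $|\xi-e^Z\cdot\eta|\lesssim L^2$. Moreover,
\[
L^{-2}|Y|_\eta\lesssim|Y|_\xi\lesssim L^2|Y|_\eta\qquad(Y\in\g).
\]
\end{lemma}

\begin{proof}
Put $t=64C_1L$, and write $\|\cdot\|$ for $|\cdot|_{\eta,t}$ and for its dual norm. Let $V$ be the sum of the eigenspaces of $A_\eta$ with eigenvalue at least $t^2$. It is stable under $B_\eta$. On $V$ we have $\|Y\|\leq\sqrt2|Y|_\eta$ and $|B_\eta|\geq A_\eta/2$. Hence every $\ell\in V^*$ equals $(Z'\cdot\eta)|_V$ for a unique $Z'\in V$, and $\|Z'\|\leq4\|\ell\|$.

Write $e^Z\cdot\eta=\eta+Z\cdot\eta+q(Z)$. If $\|Z\|\leq8L$, then $\|\ad Z\|\leq1/8$ by Lemma~\ref{lem:bracket}, and \eqref{eq:basic} gives
\[
|q(Z)(Y)|\leq\sum_{l\geq2}\frac1{l!}\bigl|\eta([Z,(\ad Z)^{l-1}Y])\bigr|\leq L\|Y\|.
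\]
Thus the map sending $Z$ to the element $Z'$ attached to $\ell=(\xi-\eta-q(Z))|_V$ preserves the ball $\|Z\|\leq8L$ of $V$. Let $Z$ be a fixed point, given by Brouwer's theorem. Then $|Z|\leq8L/t\leq1$. The form $\zeta=\xi-e^Z\cdot\eta$ vanishes on $V$ and satisfies $\|\zeta\|\leq10L$. On $V^\perp$ we have $\|Y\|\leq\sqrt2\,t|Y|$, so $|\zeta|\lesssim L^2$.

Put $g=e^Z$. We have $(\Ad(g)Y)\cdot\xi=g\cdot(Y\cdot\eta)+(\Ad(g)Y)\cdot\zeta$. By \eqref{eq:basic}, $|A_\xi\Ad(g)Y|$ and $|A_\eta Y|$ agree up to a factor $O(L^2)$. Also $|\Ad(g)Y|\asymp|Y|$. By interpolation (the Heinz inequality), $|\Ad(g)Y|_\xi$ and $|Y|_\eta$ agree up to a factor $O(L)$. Finally $|\Ad(g)^{\pm1}Y|_\eta\lesssim\|Y\|\lesssim L|Y|_\eta$.
\end{proof}

The function $\delta$ is $1$-Lipschitz in each variable, and $\delta(g\cdot\xi,\lambda)\lesssim\delta(\xi,\lambda)$ for $g$ in a compact set. Lemma~\ref{lem:cell} therefore gives, with the same $L$,
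\begin{equation}\label{eq:moderate}
L^{-2}(1+\delta(\eta,\lambda))\lesssim1+\delta(\xi,\lambda)\lesssim L^2(1+\delta(\eta,\lambda)).
\end{equation}

Let $d^*\eta=(\det A_\eta)^{-1/2}d\eta$.

\begin{lemma}\label{lem:partition}\
\begin{enumerate}[{\rm (i)}]
\item If $N>5\dim\g$, then $\int(1+|\xi-\eta|_\eta)^{-N}d^*\eta\lesssim1$ for all $\xi$.
\item There are smooth functions $c_\eta\geq0$ on $\g^*$ such that $\int c_\eta(\xi)\,d^*\eta=1$ for all $\xi$. The function $c_\eta$ is supported in $|\xi-\eta|_\eta\leq2$, and its derivatives of each order, measured in $|\cdot|_\eta$, are bounded uniformly in $\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:cell}, $|\xi-\eta|_\xi\lesssim L^3$ and $d^*\eta\lesssim L^{2\dim\g}(\det A_\xi)^{-1/2}d\eta$. This gives (i).

For (ii), take $\psi\in C_c^\infty((-1,4))$ with $\psi\geq0$ and $\psi=1$ on $[0,1]$. Put $\Psi(\xi)=\int\psi(|\xi-\eta|_\eta^2)\,d^*\eta$. By Lemma~\ref{lem:cell}, the norms at $\xi$ and $\eta$ are uniformly equivalent as soon as $|\xi-\eta|_\eta\leq2$ or $|\xi-\eta|_\xi\leq2$. Hence $\Psi\asymp1$, and the derivatives of $\Psi$ at $\xi$ are bounded in $|\cdot|_\xi$. Take $c_\eta(\xi)=\psi(|\xi-\eta|_\eta^2)/\Psi(\xi)$.
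\end{proof}

\section{Localized vectors and Langlands parameters}\label{sec:localized}

We use the following standard facts about \eqref{eq:standard}; see \cite{Kna86,Vo81,Wa92}.
\begin{enumerate}[(a)]
\item Since $\pi$ is unitary, $|\beta|\lesssim1$ \cite[Chapter XVI, \S5]{Kna86}.
\item By the Casselman--Wallach theorem, the embedding of $\pi$ extends to smooth vectors.
\item For $\beta=0$ and generic $\lambda_n$, the representation \eqref{eq:standard} is irreducible and tempered.
\item If $\pi'$ is irreducible and tempered, then $\pi'\boxtimes\overline{\pi'}$ is weakly contained in the representation $L^2(G)$ of $G\times G$.
\end{enumerate}
The closure of every orbit contains a normal element, and every normal element lies in a $\theta$-stable Cartan subalgebra. Harish-Chandra parameters are the regular points of a translate of a lattice. Hence (c) gives a constant $C_0$ with
\begin{equation}\label{eq:dense}
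\delta(\eta,\Gh)\leq C_0\qquad(\eta\in\g^*).
\end{equation}

We also note that $\pi\mapsto\kappa(\lambda_\pi)$ is a Borel map. By \cite[Chapter 6]{Vo81}, $\pi$ has the data $(M,\sigma,\beta+i\lambda_n)$ exactly when it is the constituent of \eqref{eq:standard} containing one of the lowest $K$-types, and these have multiplicity one. This amounts to the equality of two spherical trace functions, which is a Borel condition on $(\pi,\beta+i\lambda_n)$. So the map has an analytic graph and is Borel.

Let $\Pi$ be a unitary representation and let $\eta\in\g^*$. Choose a basis $Y_a$ of $\g$ which is orthonormal for $|\cdot|_\eta$, and put
\[
D(Y)=d\Pi(Y)-i\eta(Y),\qquad D_a=D(Y_a),\qquad
\gamma(\Pi,\eta)^2=\inf_u\sum_a\|D_au\|^2,
\]
where $u$ runs over the smooth unit vectors. Thus $\gamma(\Pi,\eta)$ is bounded when $\Pi$ contains a vector localized at $\eta$. The first two lemmas will also be applied to $G\times G$.

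\begin{lemma}\label{lem:weak}
If $\Pi$ is weakly contained in a family of representations $\Pi_\alpha$, then $\gamma(\Pi,\eta)\geq\inf_\alpha\gamma(\Pi_\alpha,\eta)$.
\end{lemma}

\begin{proof}
Call the infimum $\gamma$. For $f\in C_c^\infty(G)$ there are $f_a\in C_c^\infty(G)$ with $D_a\Pi(f)=\Pi(f_a)$ in every representation. The element $\sum f_a^**f_a-\gamma^2f^**f$ of $C^*(G)$ is positive in each $\Pi_\alpha$, hence in $\Pi$. Let $f$ run through an approximate identity.
\end{proof}

\begin{lemma}\label{lem:pointwise}
For any homogeneous space $G/H$ and any $\eta$, there is $\xi\in G\cdot\hp$ with $|\xi-\eta|_\eta\leq1+\gamma(L^2(G/H),\eta)$.
\end{lemma}

\begin{proof}
A smooth vector $u$ is a smooth half-density. If $Y$ lies in the stabilizer $\g_x$ of a point $x$, then $(d\Pi(Y)u)(x)$ is a real multiple of $u(x)$. Hence
\[
|\eta(Y)|^2|u(x)|^2\leq|(D(Y)u)(x)|^2\leq|Y|_\eta^2\sum_a|(D_au)(x)|^2.
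\]
The norm of $\eta|_{\g_x}$ for $|\cdot|_\eta$ is the distance from $\eta$ to $\g_x^\perp$. Integrate over $x$.
\end{proof}

Next we construct localized vectors. Let $MAN_P$ be a parabolic subgroup with $MA$ stable under $\theta$. Let $\lambda=\lambda_c+\lambda_n$ with $\lambda_c\in(\mathfrak k\cap\mathfrak m)^*$ and $\lambda_n\in\mathfrak a^*$. Let $\mathfrak l'+\mathfrak u$ be the $\theta$-stable parabolic subalgebra of $\mathfrak m_\C$ defined by $i\lambda_c$.

\begin{lemma}\label{lem:vector}
Let $\sigma$ be an irreducible unitary representation of $M$ with infinitesimal character $i\lambda_c+\rho_{\mathfrak l'}$. Suppose that it contains the representation of $\mathfrak k\cap\mathfrak m$ with highest weight $\Lambda=i\lambda_c+\rho(\mathfrak u\cap\mathfrak p_\C)-\rho(\mathfrak u\cap\mathfrak k_\C)$. Then
\[
\gamma\bigl(\Ind_{MAN_P}^G(\sigma\otimes e^{i\lambda_n}),\lambda\bigr)\lesssim1.
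\]
\end{lemma}

The hypothesis holds for a discrete series with Harish-Chandra parameter $i\lambda_c$. It also holds for the cohomologically induced representation of $M$ from which $\pi(G\cdot\lambda,\Gamma)$ is induced \cite{KV95}.

\begin{proof}
Since $\lambda$ is normal, $A_\lambda=(1+(\ad\lambda)^*\ad\lambda)^{1/2}$. So the decomposition $\g=\overline{\mathfrak n}_P+\mathfrak m+\mathfrak a+\mathfrak n_P$ is orthogonal for $|\cdot|_\lambda$.

We first work in $\sigma$. Let $\mathfrak t$ be a Cartan subalgebra of $\mathfrak k\cap\mathfrak m$ containing $\lambda_c$. Choose positive $\mathfrak t$-weights of $\mathfrak m_\C$ containing those of $\mathfrak u$, and let $\rho_c,\rho_n$ be the half sums of the compact and the noncompact ones. Let $u$ be a highest weight unit vector of weight $\Lambda$. Take an orthonormal basis of the positive weight spaces consisting of weight vectors $e_\alpha$ in $\mathfrak k_\C$ or $\mathfrak p_\C$. The commutator $[e_\alpha,\overline{e_\alpha}]$ lies in $\mathfrak t_\C$, and
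\begin{equation}\label{eq:commutator}
\|\overline{e_\alpha}u\|^2-\|e_\alpha u\|^2=\pm\langle\Lambda,\alpha\rangle,
\end{equation}
with the plus sign in the compact case. In that case $e_\alpha u=0$. Let $Z_b$ be an orthonormal basis of the centralizer of $\mathfrak t$ in $\mathfrak p\cap\mathfrak m$. Evaluating the Casimir element on $u$ and using \eqref{eq:commutator}, we get
\[
|i\lambda_c+\rho_{\mathfrak l'}|^2-|\rho_{\mathfrak m}|^2=|\Lambda|^2+2\langle\Lambda,\rho_c-\rho_n\rangle-2\sum_{e_\alpha\in\mathfrak p_\C}\|\overline{e_\alpha}u\|^2-\sum_b\|Z_bu\|^2.
\]
Both $\rho_{\mathfrak l'}$ and $\Lambda+\rho_c-\rho_n-i\lambda_c$ are bounded and orthogonal to $\lambda_c$. Hence the last two sums are bounded. By \eqref{eq:commutator},
\[
\|e_\alpha u\|^2+\|\overline{e_\alpha}u\|^2\lesssim1+|\langle i\lambda_c,\alpha\rangle|\asymp|e_\alpha|_\lambda^2
\]
for every $e_\alpha$. Since also $|\Lambda-i\lambda_c|\lesssim1$, we obtain
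\begin{equation}\label{eq:M}
\|(d\sigma(Y)-i\lambda(Y))u\|\lesssim|Y|_\lambda\qquad(Y\in\mathfrak m).
\end{equation}

In the noncompact picture of the induced representation, define a smooth vector by $F(e^Z)=\chi(Z)u$ for $Z\in\overline{\mathfrak n}_P$. Here $\chi(Z)$ is a fixed bump function of $|Z|_\lambda^2$, supported in $|Z|_\lambda\leq1$. Let $|Y|_\lambda\leq1$ and put $Y'=\Ad(e^{-Z})Y$. Then
\[
(d\Pi(Y)F)(e^Z)=-(R(Y'_{\overline{\mathfrak n}})\chi)(Z)\,u+\chi(Z)\bigl(d\sigma(Y'_{\mathfrak m})+(i\lambda_n+\rho_P)(Y'_{\mathfrak a})\bigr)u,
\]
where $R$ is differentiation from the right on $\overline N_P$. By Lemma~\ref{lem:bracket}, $\ad Z$ is bounded for $|\cdot|_\lambda$ on the support of $\chi$. So $|Y'|_\lambda\lesssim1$ and $|R(Y'_{\overline{\mathfrak n}})\chi|\lesssim1$. Moreover $Y'-Y=[Z,Y'']$ with $|Y''|_\lambda\lesssim1$, so that $|\lambda(Y'-Y)|\lesssim1$ by \eqref{eq:basic}. Together with \eqref{eq:M}, this gives $\|(d\Pi(Y)-i\lambda(Y))F\|\lesssim\|F\|$.
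\end{proof}

Here is the main result of this section.

\begin{proposition}\label{prop:gap}
For all $\pi\in\Gh$ and $\eta\in\g^*$, we have $\delta(\eta,\lambda_\pi)\lesssim1+\gamma(\pi,\eta)^2$.
\end{proposition}

\begin{proof}
Put $\gamma=\gamma(\pi,\eta)$. Since $\pi$ is admissible, the common domain of the $D_a$ embeds compactly in the space of $\pi$. So the infimum defining $\gamma$ is attained at a weak solution $u\neq0$ of
\begin{equation}\label{eq:eigen}
-\sum_aD_a^2u=\gamma^2u.
\end{equation}
This equation is elliptic on $G$. Hence all matrix coefficients of $u$ are smooth, and $u$ is a smooth vector. By (b), we may regard $u$ as a smooth solution of \eqref{eq:eigen} in the representation \eqref{eq:standard}.

By (c), choose $\lambda_n'$ with $|\lambda_n'-\lambda_n|\leq1$ such that $\pi'=\Ind(\sigma\otimes e^{i\lambda_n'})$ is irreducible, and put $\lambda'=\lambda_c+\lambda_n'$. In the compact picture, $\pi'$ and \eqref{eq:standard} have the same smooth vectors. The two actions of $Y_a$ differ by multiplication by a scalar function $h_a$ on $K$, and $|h_a|\lesssim1$ by (a) and \eqref{eq:basic}. Let $D_a'$ be the operators $D_a$ for $\pi'$. They are skew-symmetric for the inner product of $\pi'$, so \eqref{eq:eigen} gives
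\[
\gamma^2\|u\|^2=\sum_a\bigl\langle(D_a'+h_a)u,(D_a'-\overline{h_a})u\bigr\rangle .
\]
It follows that $\gamma(\pi',\eta)\lesssim1+\gamma$.

Lemma~\ref{lem:vector} gives $\gamma(\pi',\lambda')\lesssim1$. By (d) and Lemma~\ref{lem:weak},
\[
\gamma\bigl(L^2(G),(\eta,-\lambda')\bigr)\leq\gamma\bigl(\pi'\boxtimes\overline{\pi'},(\eta,-\lambda')\bigr)\lesssim1+\gamma.
\]
The moment map image of the $(G\times G)$-space $G$ consists of the pairs $(g\cdot\zeta,-\zeta)$. Thus Lemma~\ref{lem:pointwise} provides $g$ and $\zeta$ with
\[
|g\cdot\zeta-\eta|_\eta+|\zeta-\lambda'|_{\lambda'}\lesssim1+\gamma.
\]
By Lemma~\ref{lem:cell}, the orbit of $\zeta$ passes within $O(1+\gamma^2)$ of both $\eta$ and $\lambda'$.
\end{proof}

\section{A Tauberian theorem for positive definite functions}\label{sec:tauber}

In this section we prove Theorem~\ref{thm:tauber}. Keep the notation $Y_a$, $D_a$, which depends on $\eta$. For a sequence of indices $I$, let $D_I$ be the corresponding product of the $D_a$. Define
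\[
\|u\|_{\eta,j}^2=\sum_{|I|\leq j}\|D_Iu\|^2,\qquad
\|v\|_{\eta,-j}=\sup_{u\neq0\text{ smooth}}\frac{|\langle v,u\rangle|}{\|u\|_{\eta,j}}.
\]
We use the coordinates $Y=\sum y_aY_a$ on $\g$ and put $U(Y)=e^{-i\eta(Y)}\Pi(\exp Y)$. Fix a small $\epsilon>0$, depending only on $C_1$ and $\epsilon_0$. Fix $\chi\in C_c^\infty(\g)$ supported in $|Y|<\epsilon$, with $\chi(0)=1$. We quantize the functions of Lemma~\ref{lem:partition} by
\[
\op{Op}_\eta=\int_\g\chi(Y)\check c_\eta(Y)\Pi(\exp Y)\,dY,\qquad
\check c_\eta(Y)=(2\pi)^{-\dim\g}\int c_\eta(\xi)e^{-i\xi(Y)}d\xi.
\]

\begin{lemma}\label{lem:op}
For every $j$ and every vector $v$, we have $|\langle\op{Op}_\eta v,v\rangle|\lesssim\|v\|_{\eta,-j}^2$.
\end{lemma}

\begin{proof}
Consider operators $\int f(y)U(Y)\,dy$, where $f$ is supported in $|Y|<\epsilon$ and has Schwartz seminorms in $y$ bounded independently of $\eta$. They are uniformly bounded, and $\op{Op}_\eta$ is one of them by Lemma~\ref{lem:partition}~(ii). This class is stable under adjoints. We claim that it is stable under left multiplication by $D_a$, and hence also under right multiplication.

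By the formula for the differential of $\exp$,
\[
D_aU(Y)=\partial_{V(Y)}U(Y)+i\eta(V(Y)-Y_a)\,U(Y),\qquad V(Y)=\frac{\ad Y}{e^{\ad Y}-1}Y_a.
\]
Here $V(Y)-Y_a=[Y,W(Y)]$, where $W(Y)$ is a power series in $\ad Y$ applied to $Y_a$. Let $|Y|<\epsilon$ and $t=(1+|Y|_\eta)/\epsilon$. If $Y'\in\g_\C$ and $|Y'-Y|_\eta\leq\epsilon$, then $|Y'|_{\eta,t}\leq3\epsilon t$. By Lemma~\ref{lem:bracket}, $\ad Y'$ has norm at most $3C_1\epsilon\leq1$ for $|\cdot|_{\eta,t}$. Therefore
\[
|V(Y')|_\eta+|W(Y')|_\eta\lesssim t,\qquad|\eta([Y',W(Y')])|\lesssim t^2.
\]
By Cauchy's estimates, all $y$-derivatives of the coefficients are $O(1+|y|^2)$. Integration by parts proves the claim.

Thus every $D_I\op{Op}_\eta D_J$ is uniformly bounded. By duality $\|\op{Op}_\eta v\|_{\eta,j}\lesssim\|v\|_{\eta,-j}$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:projection}
For all $j,N$ and every Borel set $E\subset\Gh$,
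\[
\|p_Ev\|_{\eta,-j-N}^2\lesssim(1+\delta(\eta,E))^{-N}\|v\|_{\eta,-j}^2.
\]
\end{lemma}

\begin{proof}
The projection $p_E$ commutes with the $D_a$, and its range is weakly contained in the family $E$. By Lemma~\ref{lem:weak} and Proposition~\ref{prop:gap}, every smooth $u$ satisfies
\[
(1+\delta(\eta,E))\|p_Eu\|_{\eta,l}^2\lesssim\|p_Eu\|_{\eta,l+1}^2\qquad(l\geq0).
\]
Apply this $N$ times, and use $|\langle p_Ev,u\rangle|\leq\|v\|_{\eta,-j}\|p_Eu\|_{\eta,j}$.
\end{proof}

\begin{lemma}\label{lem:mass}
If $v$ satisfies \eqref{eq:germ} and $j\geq1$, then
\[
\|v\|_{\eta,-j}^2\lesssim\int(1+|\xi-\eta|_\eta)^{2-2j}\,dw(\xi).
\]
\end{lemma}

\begin{proof}
The one-parameter group $s\mapsto U(sY)$ has generator $D(Y)$. Taylor's formula at $s=1$ gives, for smooth $u$,
\[
u=\sum_{l<j}\frac{(-1)^l}{l!}U(Y)D(Y)^lu+\frac{(-1)^j}{(j-1)!}\int_0^1s^{j-1}U(sY)D(Y)^ju\,ds.
\]
Average this against a fixed bump function in $|y|<\epsilon$ and pair with $v$. We find a fixed finite set of functions $f\in C_c^\infty(\{|y|<\epsilon\})$ such that
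\begin{equation}\label{eq:sobolev}
\|v\|_{\eta,-j}\lesssim\sum_f\Bigl(\|U_1(f)v\|+\int_0^1s^{j-1}\|U_s(f)v\|\,ds\Bigr),
\end{equation}
where $U_s(f)=\int f(y)U(sY)\,dy$.

Define $Z$ by $e^{sZ}=e^{-sY'}e^{sY}$. By \eqref{eq:germ}, $\|U_s(f)v\|^2$ equals
\[
\iiint f(y)\overline{f(y')}\,e^{is(\xi-\eta)(Z)}\,e^{is\eta(Z-Y+Y')}\,b(sZ,\xi)\,dy\,dy'\,dw(\xi).
\]
By Lemma~\ref{lem:bracket}, the Campbell--Hausdorff series converges uniformly in $\eta$ and $s$ on a fixed complex ball in the coordinates $(y,y')$. Hence, for small $\epsilon$, the map $Y\mapsto Z$ is a diffeomorphism, and it and its inverse have uniformly bounded derivatives in these coordinates. Every term of the series for $Z-Y+Y'$ is a bracket. So $\eta(Z-Y+Y')$ is bounded with all its derivatives, by \eqref{eq:basic}. The same holds for $b(sZ,\xi)$, because $|Y_a|\leq1$. Taking $Z$ as a variable and integrating by parts, we get
\[
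\|U_s(f)v\|^2\lesssim\int(1+s|\xi-\eta|_\eta)^{2-2j}dw\leq s^{2-2j}\int(1+|\xi-\eta|_\eta)^{2-2j}dw.
\]
Insert this in \eqref{eq:sobolev}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tauber}]
If $E$ or $E^c$ is empty, the assertion follows from \eqref{eq:dense}. Otherwise put
\[
S_0=\{\eta\mid\delta(\eta,E)\leq\delta(\eta,E^c)\},\qquad\omega(\eta)=1+\max\{\delta(\eta,E),\delta(\eta,E^c)\}.
\]
The smaller of the two distances is at most $C_0$. Write $J_\eta(u)=\langle\op{Op}_\eta u,u\rangle$. For smooth $u$, the Fourier transform of $\chi(Y)\langle\Pi(\exp Y)u,u\rangle$ is a Schwartz function. Since $\int c_\eta\,d^*\eta=1$, Fourier inversion gives the absolutely convergent formula $\int J_\eta(u)\,d^*\eta=\|u\|^2$. Also $J_\eta(v)=J_\eta(p_Ev)+J_\eta(p_{E^c}v)$. Hence
\begin{equation}\label{eq:split}
m_v(E)-\int_{S_0}J_\eta(v)\,d^*\eta=\int_{\g^*\setminus S_0}J_\eta(p_Ev)\,d^*\eta-\int_{S_0}J_\eta(p_{E^c}v)\,d^*\eta.
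\end{equation}
By Lemmas~\ref{lem:op}, \ref{lem:projection} and \ref{lem:mass}, both integrands on the right are, on their domains of integration,
\[
\lesssim\omega(\eta)^{-N}\int(1+|\xi-\eta|_\eta)^{2-2j}\,dw(\xi).
\]
Take $2j-2>2N+5\dim\g$. By \eqref{eq:moderate} and Lemma~\ref{lem:partition}~(i), the right side of \eqref{eq:split} is $O(\int\omega^{-N}dw)$.

Now put $c=\int_{S_0}c_\eta\,d^*\eta$, so that $0\leq c\leq1$. By \eqref{eq:germ},
\[
\int_{S_0}J_\eta(v)\,d^*\eta=\iint c(\xi+\zeta)h_\xi(\zeta)\,d\zeta\,dw(\xi),
\]
where $h_\xi(\zeta)=(2\pi)^{-\dim\g}\int\chi(Y)b(Y,\xi)e^{-i\zeta(Y)}dY$. The functions $h_\xi$ decay rapidly, uniformly in $\xi$, and $\int h_\xi=b(0,\xi)$.

Suppose that $\xi\in S_0$ and $c(\xi+\zeta)\neq1$. Then $|\xi+\zeta-\eta|_\eta\leq2$ for some $\eta\notin S_0$. Since $\delta(\eta,E^c)\leq C_0$, \eqref{eq:moderate} gives $\omega(\xi)\lesssim1+|\zeta|$. The same bound holds if $\xi\notin S_0$ and $c(\xi+\zeta)\neq0$. Thus
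\[
|c(\xi+\zeta)-1_{S_0}(\xi)|\lesssim(1+|\zeta|)^N\omega(\xi)^{-N},
\]
and we conclude that
\[
\Bigl|m_v(E)-\int_{S_0}b(0,\xi)\,dw\Bigr|\lesssim\int\omega^{-N}dw.
\]
The right side is at most the sum of the two integrals in the theorem. Finally, $\delta(\xi,E^c)\leq C_0$ on $S\setminus S_0$, and $\delta(\xi,E)\leq C_0$ on $S_0\setminus S$. So the error made in replacing $S_0$ by $S$ is bounded by a constant times the same sum.
\end{proof}

\section{The space of closed coadjoint orbits}\label{sec:orbits}

By \cite{RS90}, each closed orbit meets the normal elements in a single $K$-orbit, $\kappa$ is continuous, and a normal representative of $\kappa(\xi)$ has norm at most $|\xi|$. Up to $K$-conjugacy there are finitely many $\theta$-stable Cartan subalgebras. For the facts on semialgebraic sets used below, see \cite{BCR,YC04}. In this section and the next, we measure the oscillation of $\kappa$ in order to compare $\delta$ with $d$.

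\begin{lemma}\label{lem:kappa}\
\begin{enumerate}[{\rm (i)}]
\item If $\lambda$ is normal, then $d(\kappa(\zeta),\kappa(\lambda))\lesssim|\zeta-\lambda|$ for all $\zeta$. In particular, for every $s>\delta(\xi,\lambda)$ there is $\xi'$ with $|\xi'-\xi|\leq s$ and $d(\kappa(\xi'),\kappa(\lambda))\lesssim s$.
\item If $|\xi'-\xi|\leq s$, then $d(\kappa(\xi'),\kappa(\xi))\lesssim s+|\xi|^{1-1/k}s^{1/k}$.
\item For large $N$ and all $s>0$, $\int_{\g^*}\op{diam}\kappa(B(\xi,s))\,(1+|\xi|)^{-N}d\xi\lesssim s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B\subset\g^*$ be connected, and suppose that all eigenvalues of all its elements lie within $t$ of a given set of at most $k^2$ complex numbers. We claim that $\op{diam}\kappa(B)\lesssim t$. On a $\theta$-stable Cartan subalgebra the eigenvalues are linear functions, and $|\cdot|$ is their $\ell^2$-norm. So $\kappa(B)$ is covered by a bounded number of sets of diameter $O(t)$. It is connected, and the claim follows.

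Assertions (i) and (ii) follow from the claim, applied to a segment, and from the eigenvalue perturbation bounds of Bauer--Fike and Ostrowski--Elsner \cite{Bh97}.

For (iii), consider the ordered real parts and the ordered imaginary parts of the eigenvalues. These are $2k$ continuous semialgebraic functions $a$ with $|a(\xi)|\leq|\xi|$. By the claim, $\op{diam}\kappa(B(\xi,s))$ is bounded by a constant times the sum of their oscillations on $B(\xi,s)$. For $R\geq s$, the integral of the oscillation of $a$ over $|\xi|\leq R$ is
\[
\int_{|t|\leq2R}\op{vol}\{\xi\mid|\xi|\leq R,\ t\in a(B(\xi,s))\}\,dt\lesssim sR^{\dim\g}.
\]
Indeed, all but finitely many level sets of $a$ lie in hypersurfaces of bounded degree. The $s$-neighborhood of such a hypersurface has volume $O(sR^{\dim\g-1})$ in a ball of radius $R$ \cite{Wo93}. For $R<s$ the same bound is trivial. Sum over dyadic $R\geq1$.
\end{proof}

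\begin{lemma}\label{lem:slice}
Let $\lambda$ be normal, with centralizer $\mathfrak l$, and put $\z=Z(\mathfrak l)^*$.
\begin{enumerate}[{\rm (i)}]
\item Suppose that $\kappa(\xi)$ is close to $\kappa(\lambda)$ and $\dim G\cdot\xi\leq\dim G\cdot\lambda$. Then $\xi$ is conjugate to a unique element $\varpi(\xi)$ of $\z$ close to $\lambda$. The map $\varpi$ is locally the restriction of a smooth map on $\g^*$.
\item For $\lambda'\in\z$ close to $\lambda$, we have $d(\kappa(\lambda'),\kappa(\lambda))=|\lambda'-\lambda|$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $(Y,\zeta)\mapsto e^Y\cdot\zeta$ from $\mathfrak l^\perp\times\mathfrak l$ to $\g$ is a local diffeomorphism at $(0,\lambda)$. So the semisimple part of $\xi$ is conjugate to some $\zeta\in\mathfrak l$ close to $\lambda$. The centralizer of $\zeta$ is contained in $\mathfrak l$. The dimension condition forces it to equal $\mathfrak l$ and forces $\xi$ to be semisimple. Thus $\zeta\in\z$.

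Two conjugate elements of $\z$ close to $\lambda$ are related by an element of the complex Weyl group which fixes $\lambda$. Such an element fixes $\z$ pointwise, and uniqueness follows. Smoothness follows from the same local diffeomorphism, taken at $\varpi(\xi)$. Assertion (ii) holds because $\z$ consists of normal elements and is orthogonal at $\lambda$ to the compact manifold $K\cdot\lambda$.
\end{proof}

In particular, Lemma~\ref{lem:slice} applies near every $\xi\in\hp$ with $\kappa(\xi)\in\cC_X$. Such an element is semisimple and has an orbit of dimension $e$.

\begin{lemma}\label{lem:regular}
Let $Q\subset\cC_X$ be compact. There is $a>0$ such that
\[
d(\kappa(\xi),\kappa(\lambda))\lesssim(1+|\xi|)^a\,\delta(\xi,\lambda)
\]
whenever $\xi\in\hp$, $\lambda$ is normal, and $\kappa(\xi)$ or $\kappa(\lambda)$ lies in $Q$.
\end{lemma}

\begin{proof}
Let $Q'\subset\cC_X$ be a compact neighborhood of $Q$ which is a finite union of balls. On the closed semialgebraic set $\hp\cap\kappa^{-1}(Q')$, consider
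\[
c(\xi)=\inf\{\|\Ad(g)\|\mid g\cdot\xi\text{ is normal}\}\geq1.
\]
This function is semialgebraic. It is locally bounded by the proof of Lemma~\ref{lem:slice}. Hence $c(\xi)\lesssim(1+|\xi|)^a$ for some $a\geq k$. If $\kappa(\xi)\in Q'$, two applications of Lemma~\ref{lem:kappa}~(i) give $d(\kappa(\xi),\kappa(\lambda))\lesssim c(\xi)\delta(\xi,\lambda)$.

Otherwise $\kappa(\lambda)\in Q$, and $1\lesssim d(\kappa(\xi),\kappa(\lambda))\lesssim1+|\xi|$. Then Lemma~\ref{lem:kappa}~(i) and (ii) give $\delta(\xi,\lambda)\gtrsim(1+|\xi|)^{1-k}$.
\end{proof}

\section{Proof of main theorems}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $\overline Y$ for the image of $Y$ in $\g/\mathfrak h$. In our chart, $\exp(-Y)\cdot0=0$ for small $Y\in\mathfrak h$. Hence, for small $Y$ and $x$,
\[
\exp(-Y)\cdot x=\alpha(Y,x)x-\alpha'(Y)\overline Y,
\]
where $\alpha$ and $\alpha'$ are smooth matrix functions with $\alpha(0,x)=\alpha'(0)=1$. Let $j(Y,x)$ be the square root of the Jacobian of this map in $x$. Then $\langle\Pi(\exp Y)v_T,v_T\rangle=F_T(Y,T\overline Y)$, where
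\[
F_T(Y,z)=\int\varphi\bigl(\alpha(Y,x/T)x-\alpha'(Y)z\bigr)\,j(Y,x/T)\,\overline{\varphi(x)}\,dx.
\]
For $|Y|<\epsilon_0$, this function has bounded support in $z$ and bounded derivatives of all orders, uniformly in large $T$. Taking its Fourier transform in $z$, we obtain
\[
\langle\Pi(\exp Y)v_T,v_T\rangle=\int_{\hp}e^{iT\xi(Y)}f_T(Y,\xi)\,d\xi,\qquad|\partial_Y^\alpha f_T(Y,\xi)|\lesssim(1+|\xi|)^{-N}.
\]
Since $F_T(0,z)=\int\varphi(x-z)\overline{\varphi(x)}\,dx$, we have $f_T(0,\xi)\,d\xi=d\nu$. This is \eqref{eq:germ}, where $w$ is the image of $d_N\xi$ under $\xi\mapsto T\xi$ and $b(Y,T\xi)=(1+|\xi|)^Nf_T(Y,\xi)$. Apply Theorem~\ref{thm:tauber} to the sets $E$ and $TS$.
\end{proof}

\begin{remark}
Theorem~\ref{thm:main} also holds for $\Ind_H^G\tau$, where $\tau$ is any unitary representation of $H$ and the test vector is $v_T\otimes u$ in a local trivialization, for a fixed smooth unit vector $u$ of $\tau$. The integrand of $F_T$ only acquires a smooth matrix coefficient of $\tau$, equal to $1$ at $Y=0$.
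\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
We may assume that $f$ is real and continuous. Put
\[
o(\xi)=\sup_{\lambda\text{ normal}}|f(\kappa(\lambda))-f(\kappa(\xi))|\,(1+T\delta(\xi,\lambda))^{-N}.
\]
Apply Theorem~\ref{thm:main}, with exponent $2N$, to
\[
E=\{\pi\mid f(\kappa(\lambda_\pi/T))>t\},\qquad S=\{\xi\mid f(\kappa(\xi))>t\}.
\]
The factor involving $\delta$ is at most $\min\{1,o(\xi)^2|t-f(\kappa(\xi))|^{-2}\}$. Integration over $t$ gives
\[
\Bigl|\int f\,d\overline m_T-\int f\,d\overline\nu\Bigr|\lesssim\int_{\hp}o(\xi)\,d_N\xi.
\]
Take $N$ large. In case (i), Lemma~\ref{lem:kappa} gives $o(\xi)\lesssim(1+|\xi|)T^{-1/k}$. This also proves weak convergence.

In case (ii), let $s>\delta(\xi,\lambda)$. Some orbit passes within $s$ of both points, and $|\lambda|\lesssim|\xi|+s$ by Lemma~\ref{lem:kappa}~(i). So $|f(\kappa(\lambda))-f(\kappa(\xi))|\lesssim s(1+|\xi|+s)^a$ for some $a$, and $o(\xi)\lesssim(1+|\xi|)^a/T$.

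In case (iii) we have $\hp=\g^*$. By Lemma~\ref{lem:kappa}~(i),
\[
o(\xi)\lesssim\sum_{l\geq0}2^{-lN}\bigl(2^l/T+\op{diam}\kappa(B(\xi,2^l/T))\bigr).
\]
Now apply Lemma~\ref{lem:kappa}~(iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weyl}]
For (i), take $E=\{\pi\mid\kappa(\lambda_\pi/T)\in\Omega\}$ and $S=\hp\cap\kappa^{-1}(\Omega)$. By Lemma~\ref{lem:regular}, the distances in Theorem~\ref{thm:main} are $\gtrsim T(1+|\xi|)^{-a}d_\Omega(\kappa(\xi))$. Apply that theorem with an exponent at least $(a+1)N$.

For (ii) we work near a point of $\kappa(\hp)\cap\cC_X$. By Lemma~\ref{lem:slice}, $\kappa$ is given there by a smooth semialgebraic map $\varpi\colon\mathcal U\to\z$ on an open set $\mathcal U\subset\hp$. The characteristic polynomial is finite-to-one on $\z$, so $\varpi$ has generic rank $r$. Note that $r\geq1$, since $\mathcal U$ is open and consists of semisimple elements. The nonsmooth points of $\varpi(\mathcal U)$ and the images of the points of rank less than $r$ form a semialgebraic set of dimension less than $r$. The preimage of its closure is a null set.

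Let $\lambda\in\varpi(\mathcal U)$ lie outside this closure, and put $y=\kappa(\lambda)$. Near $\lambda$, the set $\varpi(\mathcal U)$ is a manifold of dimension $r$, and $\varpi$ is a submersion onto it. The preimage of a small closed ball around $\lambda$ is closed and semialgebraic. On it, the Jacobian of $\varpi$ is therefore bounded below by a negative power of $1+|\xi|$. The fibers of $\varpi$ have uniformly polynomial volume growth. By the coarea formula, $\varpi_*(d_N\xi)$ has a bounded density near $\lambda$ when $N$ is large, and so does $\varpi_*\nu$. For $\overline\nu$-almost every $y$, the function $\widehat\varphi$ is nonzero at some point of the fiber over $\lambda$. The density of $\varpi_*\nu$ is then also bounded below near $\lambda$. By Lemma~\ref{lem:slice}~(ii), $\overline\nu(B(y,s))\asymp s^r$ for small $s$.

For $\Omega=B(y,s)$ we have $d_\Omega(y')\geq|d(y',y)-s|$. If $s=R/T\leq\epsilon$, the error in (i) is therefore
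\[
\lesssim\int_0^{2\epsilon}(1+T|t-s|)^{-N}t^{r-1}dt+T^{-N}\lesssim s^{r-1}/T=s^r/R.\qedhere
\]
\end{proof}

For the rest of this section, let $X$ be unimodular and locally algebraic. We use the algebraic theorem of Harris and Oshima.

\begin{fact}[{\cite[Theorem 4.3]{HO24}}]\label{fact:algebraic}
Every $\pi\in\supp L^2(X)$ has at least one of the following properties.
\begin{enumerate}[{\rm (1)}]
\item $\pi=\pi(\cO,\Gamma)$, where $\cO$ is in the good range, $\dim\cO=e$, and $G_\C\cdot\cO$ meets $\mathfrak a_X^*$.
\item The infinitesimal character of $\pi$ is within a bounded distance of an element of $Z(\mathfrak l_X)^*$ whose centralizer is strictly larger than $\mathfrak l_X$.
\end{enumerate}
\end{fact}

The infinitesimal character of $\pi$ is $i\lambda_\pi+O(1)$. A compactness argument then gives the following.
\begin{quote}
$(*)$ Let $Q\subset\cC_X$ be compact and let $T$ be large. Every $\pi\in\supp L^2(X)$ with $\kappa(\lambda_\pi/T)\in Q$ is of type (1), and $\cO/T$ is within $O(1/T)$ of $\kappa(\lambda_\pi/T)$ in $\cC$.
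\end{quote}
After conjugation we may assume that $\mathfrak l$ is $\theta$-stable, so that $\z$ consists of normal elements.

\begin{proof}[Proof of Corollary~\ref{cor:series}]
Let $\Omega$ be the open set of points of $\cC_X$ near which every closed orbit of dimension $e$ meets $\zr$. It contains $\kappa(\zr)$ by Lemma~\ref{lem:slice}. By $(*)$ and weak convergence, $\liminf m_T(\Gh^{\mathfrak l})\geq\overline\nu(\Omega)\geq\overline\nu(\kappa(\zr))$.

Conversely, for $\pi\in\Gh^{\mathfrak l}$ the point $\kappa(\lambda_\pi/T)$ is within $O(1/T)$ of the closed set $\kappa(\z)$. So $\limsup m_T(\Gh^{\mathfrak l})\leq\overline\nu(\kappa(\z))$. Since $\overline\nu(\cC_X)=1$, both bounds equal $\nu(\hp\cap G\cdot\zr)$.

For the second assertion, let $\Omega$ be the open set of points of $\cC_X$ near which every orbit as in Fact~\ref{fact:algebraic}~(1) is elliptic. There are only countably many pairs $(\cO,\Gamma)$ with $\cO$ elliptic, and an atom of $m_T$ is a subrepresentation of $L^2(X)$. Hence $(*)$ gives $\liminf m_T(\op{Disc}(X))\geq\overline\nu(\Omega)$.

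It remains to see that $\kappa(\xi)\in\Omega$ for almost every elliptic $\xi\in\hp$. For each of the finitely many classes of $\mathfrak l$, the set $\z\cap G_\C\cdot\mathfrak a_X^*$ is a finite union of real subspaces of dimension at most $r$. If one of them is not entirely elliptic, its elliptic elements form a subspace of dimension less than $r$. By the definition of $r$, the elements of $\hp$ conjugate into such a subspace form a null set. For the other elliptic $\xi$ with $\kappa(\xi)\in\cC_X$, Lemma~\ref{lem:slice} shows that $\kappa(\xi)\in\Omega$.
\end{proof}

\begin{remark}
Fact~\ref{fact:HO} can now be recovered as follows. Since $\widehat\varphi$ is analytic, $\supp\overline\nu$ is the closure of $\kappa(\hp)$. If $\lambda\in\overline{G\cdot\hp}\cap\zr$, every neighborhood of $\kappa(\lambda)$ therefore has positive $\overline m_T$-measure for large $T$. By $(*)$ and Lemma~\ref{lem:slice}, $\lambda$ lies in the asymptotic cone. Conversely, if $\lambda\in\zr$ and $\pi(G\cdot\lambda,\Gamma)\in\supp L^2(X)$, then Lemmas~\ref{lem:weak}--\ref{lem:vector} place $\lambda$ within $O(1+|\lambda|^{1/2})$ of $G\cdot\hp$.
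\end{remark}

\section{Examples}\label{sec:examples}

\subsection{The circle}
Let $G=X=\R/2\pi\mathbb Z$. The measure $\overline m_T$ is supported on $T^{-1}\mathbb Z$ and gives the point $l/T$ the mass $(2\pi T)^{-1}|\widehat\varphi(l/T)|^2$. The mass of a window of radius $R$ thus jumps by a proportion $\asymp1/R$ as $R$ varies. So the error in Theorem~\ref{thm:weyl} is optimal. The $1$-Lipschitz function $\op{dist}(\cdot,T^{-1}\mathbb Z)$ shows that the uniform rate $T^{-1}$ in Theorem~\ref{thm:limit} is optimal too.

\medskip
In the remaining examples we take $\varphi$ radial. The $\nu$-measure of a cone in $\hp$ is then its standard Gaussian measure.

\subsection{Quotients by discrete subgroups}
Let $H$ be any discrete subgroup of $\op{SL}(2,\R)$, and let $E$ be the set of discrete series of $\op{SL}(2,\R)$. In orthonormal coordinates the elliptic cone $S$ is given by $q=z^2-x^2-y^2>0$. For $\pi\notin E$, the element $\lambda_\pi$ lies in the plane $z=0$. An orbit passing within $s$ of it has $q\leq s^2$, so all its points are within $s$ of $\g^*\setminus S$. The same argument applies with $E$ and $E^c$ exchanged. Thus the distances in Theorem~\ref{thm:main} are at least $T$ times the distance from $\xi$ to the nilpotent cone, and
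\[
m_T(E)=1-\frac1{\sqrt2}+O(T^{-1}).
\]
Here the boundary of $S$ consists entirely of nilpotent elements.

Now let $H$ be any discrete subgroup of $\op{GL}(k,\R)$, and let $\mathfrak l$ be the diagonal Cartan subalgebra. By Corollary~\ref{cor:series}, the limiting share of the principal series $\Gh^{\mathfrak l}$ is the probability that a real Gaussian matrix has only real eigenvalues. By Edelman's formula \cite{Ed97}, it equals $2^{-k(k-1)/4}$.

\subsection{\texorpdfstring{$\op{GL}(k,\R)/\op{GL}(k-1,\R)$}{GL(k,R)/GL(k-1,R)}}
Let $k\geq3$. An element of $\hp$ has the block form $\left(\begin{smallmatrix}a&{}^tu\\u'&0\end{smallmatrix}\right)$ with $u,u'\in\R^{k-1}$. Its characteristic polynomial is $t^{k-2}(t^2-at-u\cdot u')$. There are two series, according to whether the two nonzero eigenvalues are real or not. The second is induced from a relative discrete series of $\op{GL}(2,\R)$ and a character of $\op{GL}(k-2,\R)$. By Corollary~\ref{cor:series}, its limiting share is the Gaussian probability of $a^2+4\,u\cdot u'<0$.

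For $k=3$, the variable $u\cdot u'$ has density $\frac12e^{-|t|}$, and the share is $1/\sqrt6$. For $k=5$, where $L^2(X)$ is not tempered \cite{BK15}, the density is $\frac14(1+|t|)e^{-|t|}$, and the share is $\frac{13}{24}\sqrt{2/3}$.

\end{document}
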